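\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\sS}{\mathscr S}
\newcommand{\bA}{\mathbf A}
\newcommand{\tG}{\tilde G}
\newcommand{\GD}{\mathbb G_m^\Delta}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[A short proof of Luna's conjecture]{Wonderful varieties: a short proof of Luna's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

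\begin{document}

\begin{abstract}
The invariant Hilbert scheme attached to a spherical system is shown to be smooth by means of the Kodaira--Akizuki--Nakano vanishing theorem and the deformation theory of quadric cones. This gives a short proof of Cupit-Foutou's realization of wonderful varieties, and of both existence and uniqueness in Luna's conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A wonderful variety of a complex reductive group $G$ is a smooth complete $G$-variety whose orbit closures are arranged like the coordinate subspaces of an affine space. Flag varieties and the complete symmetric varieties of \cite{DP} are the basic examples. In \cite{Lu2}, Luna reduced the classification of spherical homogeneous spaces to that of wonderful varieties. He attached to each of these a combinatorial object, its \emph{spherical system}, and conjectured that every spherical system comes from exactly one wonderful variety.

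Uniqueness was proved by Losev \cite{Lo}. Existence was obtained by Bravi and Pezzini \cite{BP1,BP2,BP3}, who reduce the problem to a list of primitive systems and treat these one by one. A different route was opened by Cupit-Foutou \cite{C1,C2}, after work of Jansou \cite{J}, Bravi and Cupit-Foutou \cite{BC} and Brion \cite{Br2}. She attaches to a spherical system $\sS$ an open subscheme $\Hilb(\sS)$ of an invariant Hilbert scheme of Alexeev and Brion \cite{AB}, and realizes the wonderful variety as a quotient of the universal family. The hard step is to show that $\Hilb(\sS)$ is an affine space of the right dimension. In \cite{C2} it rests on long root-by-root computations of a tangent space and of an obstruction space. The second proof of uniqueness, by Avdeev and Cupit-Foutou \cite{AC}, also relies on a full computation of tangent spaces.

We keep the scheme and the quotient of \cite{C2}, but we compute neither of these spaces. Obstructions are graded by the root lattice, and we examine one degree $\gamma$ at a time. Let $Y$ be the flag variety which is to become the closed orbit. If $-K_Y-\gamma$ is ample, the obstruction on the open orbit vanishes by the Kodaira--Akizuki--Nakano theorem. If not, some simple root pairs with $\gamma$ so positively that the problem can be solved on the fibres of the corresponding fibration. The only singularities met in this way are quadric cones and products of two of them. Once smoothness is known, the tangent weights are found by counting dimensions.

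The first two sections recall wonderful varieties and spherical systems. The third one proves smoothness, with the help of a vanishing lemma established in the appendix. The fourth section contains the main results. For spherically closed systems, the two theorems below are those stated in \cite{C2}.

\begin{theorem}[Theorem~\ref{hilb}]
Let $\sS$ be a spherical system with set of spherical roots $\Sigma$. Then $\Hilb(\sS)$ is an affine space on which the adjoint torus acts linearly with weights $-n_\sigma\sigma$ $(\sigma\in\Sigma)$, where $n_\sigma\in\{1,2\}$. If $\sS$ is spherically closed, every $n_\sigma$ equals $1$.
\end{theorem}

Let $\cX\to\mathbb A^\Sigma$ be the pull-back of the universal family under $(t_\sigma)\mapsto(t_\sigma^{n_\sigma})$. It is acted on by the product $\tG$ of $G$ with a torus, and by the torus $\GD$, where $\Delta$ is the set of colors of $\sS$. Let $\mathring\cX$ be the union of the open $\tG$-orbits of the fibres.

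\begin{theorem}[Theorem~\ref{existence}]
The geometric quotient $\mathring\cX/\GD$ exists. It is a wonderful $G$-variety with spherical system $\sS$, and its total coordinate ring is $k[\cX]$.
\end{theorem}

\begin{corollary}[Corollary~\ref{luna}]
Wonderful $G$-varieties are classified, up to isomorphism, by the spherical systems of $G$.
\end{corollary}

Besides standard tools, we use two results. The first is Luna's description of the invariants of a given wonderful variety (Theorem~\ref{invariants}), which is presupposed by the statement of the conjecture. The second is the finiteness theorem of Alexeev and Brion (Theorem~\ref{AB}), whose proof is independent of any classification. The only wonderful varieties assumed to exist are those of rank one, which enter the definition of a spherical system.

Several ideas are borrowed. Our use of the Akizuki--Nakano theorem is a twisted form of the classical proof that Fano manifolds are unobstructed. Comparing the deformations of a cone with those of an open subset goes back to Schlessinger \cite{S}. The degree arguments of Section~\ref{local} are modelled on Demazure's description of vector fields on toric varieties \cite{De}. Smoothness and the finiteness theorem are already combined in \cite{C1}.

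\bigbreak
\paragraph{\textbf{Notation}}
The ground field is $k=\mathbb C$. The group $G$ is semisimple and simply connected; other groups are covered by Remark~\ref{variants}. We fix opposite Borel subgroups $B=TU$ and $B^-$ with common maximal torus $T$. We write $T_\ad$ for the adjoint torus, $S$ for the set of simple roots, $\omega_\alpha$ for the fundamental weights and $V(\lambda)$ for the simple module of highest weight $\lambda$. The support of a combination $\gamma$ of simple roots is $\Supp\gamma$.

A character $\mu$ of a parabolic subgroup $Q\supset B^-$ defines a line bundle $\cL_\mu$ on $G/Q$, whose fibre at the base point has weight $\mu$. By the Borel--Weil--Bott theorem \cite{Bo}, $H^0(\cL_\mu)$ is $V(\mu)$ if $\mu$ is dominant and $0$ otherwise, and
\begin{equation}\label{bott}
V(\lambda)\subset H^1(\cL_\mu)\ \Longrightarrow\ \lambda-\mu=(\langle\lambda,\alpha^\vee\rangle+1)\,\alpha\ \text{ for some }\alpha\in S.
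\end{equation}
The same notation is used for the product of $G$ with a torus.

\section{Wonderful varieties}

The material of this section can be found in \cite[\S\S2.1, 2.2, 3.1]{Br2}.

\begin{definition}
A smooth complete $G$-variety is \emph{wonderful} of rank $r$ if it has a dense orbit whose complement consists of $r$ smooth prime divisors with normal crossings, and if its orbit closures are exactly the partial intersections of these divisors.
\end{definition}

\subsection{Combinatorial invariants}
A wonderful variety $X$ has a dense $B$-orbit \cite{Lu1}. Its \emph{colors} are the prime divisors which are stable under $B$ but not under $G$. They form a basis $\Delta_X$ of $\operatorname{Pic}X$. The complement $X_B$ of their union is an affine space meeting every $G$-orbit.

The equation in $X_B$ of a $G$-stable prime divisor is a $B$-eigenvector, and the opposite of its weight is a \emph{spherical root} of $X$. The set $\Sigma_X$ of spherical roots is linearly independent. We write $X_\sigma$ for the divisor corresponding to $\sigma$, and define integers $c_X(D,\sigma)$ by
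$$
[X_\sigma]=\sum_{D\in\Delta_X}c_X(D,\sigma)\,[D].
$$
Let $\Delta_X(\alpha)$ be the set of colors moved by the minimal parabolic subgroup attached to $\alpha\in S$, and let $\bA_X$ be the union of the $\Delta_X(\alpha)$ with $\alpha\in S\cap\Sigma_X$. The closed orbit is $G/Q$ with $Q\supset B^-$; let $S^p_X$ be the set of simple roots of the Levi subgroup of $Q$. We set $\sS_X=(S^p_X,\Sigma_X,\bA_X)$, where $\bA_X$ carries the pairing $c_X$.

\subsection{Total coordinate ring}
This is the $\mathbb Z\Delta_X$-graded $G$-algebra
$$
R(X)=\bigoplus_{E\in\mathbb Z\Delta_X}H^0(X,\cO_X(E)).
$$
Let $t_\sigma$ and $f_D$ be the canonical sections of $X_\sigma$ and of $D\in\Delta_X$. The $t_\sigma$ are $G$-invariant. Up to scalars, the homogeneous $B$-eigenvectors of $R(X)$ are the monomials in the $t_\sigma$ and $f_D$. Hence
\begin{equation}\label{cox}
R(X)=k[t_\sigma:\sigma\in\Sigma_X]\otimes\bigoplus_{E\in\mathbb N\Delta_X}V_E,
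\end{equation}
where $V_E$ is the simple module generated by the canonical section of $E$. Since no color contains a $G$-orbit, $V_E$ has no base point.

\section{Spherical systems}

We use Luna's axioms in the form given in \cite[\S1.2]{BP3}; see also Remark~\ref{variants}. Call a pair $(S^p,\sigma)$ \emph{compatible} if there is a wonderful $G$-variety $W$ with $S^p_W=S^p$ and $\Sigma_W=\{\sigma\}$. In that case $\sigma$ is orthogonal to $S^p$ and is a non-negative combination of simple roots. Compatible pairs are listed in \cite{A,W}. We need one more fact from this list: two distinct proportional characters $\sigma$ occurring in it differ by a factor $2$.

\begin{definition}
Let $S^p\subset S$, let $\Sigma$ be a linearly independent set of characters of $T$, and let $\bA$ be a finite set with a pairing $c:\bA\times\Sigma\to\mathbb Z$. For $\alpha\in S\cap\Sigma$ put $\bA(\alpha)=\{D\in\bA:c(D,\alpha)=1\}$. For $\alpha,\beta\in S$ write $\alpha\sim\beta$ if they are orthogonal and $\alpha+\beta\in\Sigma\cup2\Sigma$. The triple $\sS=(S^p,\Sigma,\bA)$ is a \emph{spherical system} if the following hold for all $\sigma\in\Sigma$.
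\begin{itemize}
\item[(A1)] For $D\in\bA$ one has $c(D,\sigma)\le1$, and equality implies $\sigma\in S$.
\item[(A2)] Each $\bA(\alpha)$ has two elements, and these sets cover $\bA$.
\item[(A3)] $\sum_{D\in\bA(\alpha)}c(D,\sigma)=\langle\sigma,\alpha^\vee\rangle$ for $\alpha\in S\cap\Sigma$.
\item[($\Sigma$1)] If $\alpha\in S$ and $2\alpha\in\Sigma\setminus\{\sigma\}$, then $\langle\sigma,\alpha^\vee\rangle\in2\mathbb Z_{\le0}$.
\item[($\Sigma$2)] If $\alpha\sim\beta$, then $\langle\sigma,\alpha^\vee\rangle=\langle\sigma,\beta^\vee\rangle$.
\item[(S)] The pair $(S^p,\sigma)$ is compatible.
\end{itemize}
It is \emph{spherically closed} if $(S^p,2\sigma)$ is compatible for no $\sigma\in\Sigma\setminus S$.
\end{definition}

\subsection{Colors and weights}
By ($\Sigma$2) and (S), a simple root $\alpha$ is related by $\sim$ to at most one root, and if it is related to one, then $\alpha\notin S^p\cup\Sigma\cup\frac12\Sigma$. The set $\Delta$ of \emph{colors} of $\sS$ is the disjoint union of $\bA$ and of symbols $D_\alpha$, for $\alpha\in S\setminus(S^p\cup\Sigma)$, where $D_\alpha=D_\beta$ if $\alpha\sim\beta$. Put
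$$
\Delta(\alpha)=\begin{cases}\emptyset&\text{if }\alpha\in S^p,\\ \bA(\alpha)&\text{if }\alpha\in\Sigma,\\ \{D_\alpha\}&\text{otherwise,}\end{cases}
\qquad
e_\alpha=\begin{cases}2&\text{if }2\alpha\in\Sigma,\\1&\text{otherwise.}\end{cases}
$$
Extend $c$ by $c(D_\alpha,\sigma)=\langle\sigma,\alpha^\vee\rangle/e_\alpha$, and let $\omega_D$ be the sum of the $e_\alpha\omega_\alpha$ over all $\alpha$ with $D\in\Delta(\alpha)$. Pairing with the simple coroots gives
\begin{equation}\label{sigma}
\sigma=\sum_{D\in\Delta}c(D,\sigma)\,\omega_D\qquad(\sigma\in\Sigma).
\end{equation}

As in \cite{C2}, let $C\subset\GD$ be the common kernel of the characters $\hat\sigma=\sum_Dc(D,\sigma)D$. Let $\chi_D$ be the restriction of the $D$-th coordinate to the identity component $C^\circ$, and set
$$
\tG=G\times C^\circ,\qquad\lambda_D=(\omega_D,\chi_D).
$$
An element of $\mathbb Z\Delta$ is trivial on $C^\circ$ exactly when it is a rational combination of the $\hat\sigma$. As $\Sigma$ is linearly independent, \eqref{sigma} shows that the $\lambda_D$ are linearly independent too. Let $\Lambda$ be the lattice and $\Gamma$ the monoid which they generate.

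We view roots and spherical roots as weights of $\tG$ trivial on $C^\circ$. Then
\begin{equation}\label{span}
\Sigma\subset\Lambda\qquad\text{and}\qquad\Lambda\cap\mathbb ZS\subset\mathbb Q\Sigma.
\end{equation}
For $\lambda\in\Lambda$ write $\lambda=\sum_Dc(D,\lambda)\lambda_D$. This extends the pairing $c$, and
\begin{equation}\label{coroot}
\langle\lambda,\alpha^\vee\rangle=e_\alpha\sum_{D\in\Delta(\alpha)}c(D,\lambda)\qquad(\lambda\in\Lambda,\ \alpha\in S).
\end{equation}

\subsection{The system of a wonderful variety}
The next statement is due to Luna \cite{Lu2}; see also \cite[\S1.2]{BP3}. The formula for the weights is due to Foschi; see \cite[Lemma 30.24]{T}.

\begin{theorem}\label{invariants}
If $X$ is wonderful, then $\sS_X$ is a spherical system. The colors of $X$ are identified with those of $\sS_X$, compatibly with the sets $\Delta(\alpha)$ and the pairings. The section $f_D$ has weight $\omega_D$.
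\end{theorem}

\section{Invariant Hilbert schemes}

From now on we fix a spherical system $\sS$ and put $V=\bigoplus_{D\in\Delta}V(\lambda_D)^*$.

\subsection{Definition and toric action}
The scheme $\Hilb(\sS)$ is the open subscheme of the invariant Hilbert scheme which parametrizes the irreducible closed $\tG$-subvarieties of $V$ that span $V$ and whose coordinate ring is isomorphic to $\bigoplus_{\lambda\in\Gamma}V(\lambda)$ as a module. We shall use its description by multiplication laws. Fix highest weight vectors $f_\lambda\in V(\lambda)$ and write $f_D$ for $f_{\lambda_D}$.

\begin{definition}
A \emph{family} over a $k$-algebra $A$ is a $\tG$-equivariant structure of commutative $A$-algebra on $R=A\otimes\bigoplus_{\lambda\in\Gamma}V(\lambda)$ such that $f_\lambda f_\mu=f_{\lambda+\mu}$. The matrix coefficients of the components $V(\lambda)\otimes V(\mu)\to A\otimes V(\nu)$ of the product are its \emph{structure constants of type $\lambda+\mu-\nu$}.
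\end{definition}

The $V(\lambda_D)$ generate $R$ over $A$, so $\Spec R$ is closed in $V\times\Spec A$.

\begin{theorem}[Alexeev--Brion]\label{AB}
{\rm(i)} $\Hilb(\sS)$ is the spectrum of a finitely generated algebra $\mathcal H$, and homomorphisms $\mathcal H\to A$ correspond naturally to families over $A$.

{\rm(ii)} The torus $T_\ad$ acts on $\Hilb(\sS)$, an element $s$ multiplying the structure constants of type $\gamma$ by $\gamma(s)^{-1}$.

{\rm(iii)} This action has finitely many orbits.
\end{theorem}

These statements hold for any linearly independent dominant weights. See \cite[1.12, 1.17, 2.7, 2.10]{AB} for (i), \cite[2.11]{AB} for (ii) and \cite[3.4]{AB} for (iii).

A family is determined by its structure constants, so those of the universal family generate $\mathcal H$. We grade $\mathcal H$ by giving degree $\gamma$ to the constants of type $\gamma$. All degrees lie in $\Lambda\cap\mathbb NS$. The constants of type $0$ are scalars, so $\mathcal H_0=k$.

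A family over a $\Lambda$-graded algebra $A$ is \emph{graded} if $\mathcal H\to A$ preserves degrees. This means that $R$ is a graded algebra when $V(\lambda)$ is put in degree $\lambda$. The torus $\GD=GL(V)^{\tG}$, whose character group we identify with $\Lambda$, then acts on $\Spec R$.

\subsection{Open subsets of the most degenerate fibre}\label{open}
Let $X_0\subset V$ be the fibre at which all structure constants of non-zero type vanish. By \cite{VP},
$$
X_0=\tG\cdot\bigoplus_{D\in\Delta}kv_D,
$$
where $v_D\in V(\lambda_D)^*$ is a lowest weight vector. For $J\subset\Delta$, let $O_J\subset X_0$ be the open set where the components indexed by $\Delta\setminus J$ are all non-zero. Taking the lines spanned by these components gives an equivariant map
$$
p_J:O_J\to\tG/Q_J .
$$
Here $Q_J$ is the parabolic subgroup containing $B^-$ whose Levi subgroup $L_J$ has simple roots $S_J=\{\alpha\in S:\Delta(\alpha)\subset J\}$. The map $p_J$ is Zariski locally trivial, with affine fibre
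$$
Z_J\times\mathbb G_m^{\Delta\setminus J},\qquad\text{where}\quad Z_J=L_J\cdot\bigoplus_{D\in J}kv_D .
$$
In particular, a degree $\nu$ occurs in $p_{J*}\cO$ only if $c(D,\nu)\ge0$ for all $D\in J$. We write $D$ for $\{D\}$ in subscripts. Three kinds of subsets $J$ will be used.

\subsubsection{}
For $J=\emptyset$, put $Y=\tG/Q_\emptyset$. Then $O_\emptyset\to Y$ is a $\GD$-torsor, and $p_{\emptyset*}\cO=\bigoplus_{\nu\in\Lambda}\cL_\nu$.

\subsubsection{}
For $D\in\bA$ we have $S_D=S^p$, and $Z_D$ is a line. So $O_D$ is smooth over $Y$, and $p_{D*}\cO$ is the sum of the $\cL_\nu$ with $c(D,\nu)\ge0$.

\subsubsection{}\label{table}
For $\alpha\in S\setminus S^p$, let $F_\alpha$ be the fibre of the projection from $Y$ to the flag variety attached to $S^p\cup\{\alpha\}$. It is a flag variety of Picard number one. Let $d_\alpha$ be its dimension, and write $K_{F_\alpha}=\cO(-m_\alpha)$. If $d_\alpha\le3$, then $F_\alpha$ is a projective space, with $m_\alpha=d_\alpha+1$, or a quadric threefold, with $m_\alpha=3$.

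Let $J=\Delta(\alpha)$ with $d_\alpha\le3$. Then $Z_J$ is a vector space or a non-degenerate quadric cone:
$$
\begin{array}{l|l|l}
 & Z_J&\tau\\ \hline
\alpha\in\Sigma&\{\det=0\}\subset k^2\oplus k^2&\alpha\\
2\alpha\in\Sigma&\{\mathrm{disc}=0\}\subset S^2k^2&2\alpha\\
\alpha\sim\alpha'&\{\det=0\}\subset k^2\otimes k^2&\alpha+\alpha'\\
\text{otherwise, }F_\alpha=\mathbb P^{d}&k^{d+1}&\\
\text{otherwise, }F_\alpha\text{ a quadric threefold}&\text{the cone over }F_\alpha\text{ in }k^5&
\end{array}
$$
Indeed, in the last two rows $S_J=S^p\cup\{\alpha\}$ and $\omega_{D_\alpha}=\omega_\alpha$. In the first three rows $S_J=S^p\cup\Supp\tau$; for the first one, note that $\bA(\beta)=\bA(\alpha)$ forces $\langle\alpha,\beta^\vee\rangle=2$ by (A3), so $\beta=\alpha$. Since $\tau\in\Sigma\cup2\Sigma$, the roots in $\Supp\tau$ are orthogonal to $S^p$, and each gives a factor $SL_2$ of $L_J$.

In these three rows, let $\delta\in\Lambda$ be the degree of the quadratic equation. Then the equation has weight $\delta-\tau$, and $c(D,\delta)=c(D,\tau)$ for $D\in J$.

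\subsection{Invariant infinitesimal deformations}\label{local}
Let $A'\to A$ be a surjection of $\Lambda$-graded local Artinian algebras. Assume that its kernel is a line $k\varepsilon$ whose degree $\gamma$ is a sum of at least two simple roots. Let $R$ be a graded family over $A$ with closed fibre $X_0$. Our aim is to lift $R$ to $A'$.

Let $\cX_J$ be the open subscheme of $\Spec R$ supported on $O_J$. A \emph{lifting} of $\cX_J$ is a flat $(\tG\times\GD)$-equivariant deformation of it over $A'$. Denote by $\cT^i_J$ the part of degree $-\gamma$ of $p_{J*}\mathcal Ext^i(\Omega_{O_J},\cO_{O_J})$. It is a homogeneous vector bundle on $\tG/Q_J$.

\begin{lemma}\label{criterion}
Assume that $Z_J$ is a complete intersection.

{\rm(i)} If $H^2(\cT_J^0)^{\tG}=H^1(\cT_J^1)^{\tG}=0$, then $\cX_J$ has a lifting.

{\rm(ii)} If $H^1(\cT_J^0)^{\tG}=H^0(\cT_J^1)^{\tG}=0$, then any two liftings are isomorphic.
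\end{lemma}

\begin{proof}
Consider a flat representable morphism of algebraic stacks, with cotangent complex $\mathbb L$, and a square-zero extension of its base by an ideal with pull-back $\mathcal I$. The obstruction to a flat deformation lies in $\Ext^2(\mathbb L,\mathcal I)$. When it vanishes, the isomorphism classes of deformations form a torsor under $\Ext^1(\mathbb L,\mathcal I)$; see \cite[Theorem 1.4]{O}.

Apply this to the quotient of $\cX_J\to\Spec A$ by the reductive group $\tG\times\GD$. Since $O_J$ is a reduced local complete intersection, the two groups are the $\tG$-invariants of degree $-\gamma$ in $\Ext^i(\Omega_{O_J},\cO_{O_J})$, and the sheaves $\mathcal Ext^i$ vanish for $i\ge2$. As $p_J$ is affine, the local-to-global spectral sequence gives the result.
\end{proof}

Call a color $D$ \emph{positive} if $c(D,\gamma)>0$. Call a root $\alpha\in S\setminus S^p$ \emph{critical} if $\langle\gamma,\alpha^\vee\rangle\ge m_\alpha$.

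For an affine variety $Z$ put $T^i(Z)=\Ext^i(\Omega_Z,\cO_Z)$. Then
\begin{equation}\label{kunneth}
T^i(Z'\times Z'')=\bigl(T^i(Z')\otimes k[Z'']\bigr)\oplus\bigl(k[Z']\otimes T^i(Z'')\bigr).
\end{equation}
Locally over $\tG/Q_J$, the variety $O_J$ is the product of $Z_J$ with a variety on which $\mathbb G_m^J$ acts trivially. Moreover $k[Z_J]$ is $\mathbb N^J$-graded. So if $J$ is non-empty and consists of positive colors, then
\begin{equation}\label{fibrewise}
\cT^i_J=0\ \text{ whenever $T^i(Z_J)$ vanishes in multidegree }(-c(D,\gamma))_{D\in J}.
\end{equation}

\begin{lemma}\label{single}
Let $D\in\bA$ be positive. Then $\cT^1_D=0$, and $\cT^0_D$ is $\cL_{-\gamma}$ if $c(D,\gamma)=1$ and $0$ otherwise. Any two liftings of $\cX_D$ are isomorphic.
\end{lemma}

\begin{proof}
The variety $O_D$ is smooth. A derivation of $p_{D*}\cO$ of degree $-\gamma$ kills the $\cL_\nu$ with $c(D,\nu)=0$. It therefore amounts to an $\cO_Y$-linear map from $\cL_{\lambda_D}$ to the part of degree $\lambda_D-\gamma$. This gives $\cT_D^0$. Since $\gamma\notin S$, we have $H^1(\cL_{-\gamma})^{\tG}=0$ by \eqref{bott}, and Lemma~\ref{criterion}(ii) applies.
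\end{proof}

\begin{lemma}\label{product}
Let $J'$ and $J''$ be disjoint non-empty sets of positive colors, with union $J$. Suppose that $Z_J$ splits accordingly as $Z'\times Z''$, each factor being a vector space or a quadric cone. Then $\cX_J$ has a lifting.
\end{lemma}

\begin{proof}
The first summand of \eqref{kunneth} has non-negative degrees at the colors of $J''$, and the second at those of $J'$. Hence $\cT^0_J=\cT^1_J=0$ by \eqref{fibrewise}.
\end{proof}

\begin{lemma}\label{root}
Let $\alpha$ be critical with $d_\alpha\le3$, and suppose that $J=\Delta(\alpha)$ consists of positive colors. Then $\cX_J$ has a lifting. It is unique up to isomorphism, except possibly when $\gamma=\tau$ in one of the first three rows of the table.
\end{lemma}

\begin{proof}
A vector space has no vector field of degree $\le-2$. A non-degenerate quadric cone $\{q=0\}$ has no vector field of negative degree, and its $T^1$ is the line $\operatorname{Hom}(kq,k)$, of degree $-2$. By \eqref{fibrewise} we get $\cT^0_J=0$ in every row of the table. We also get $\cT^1_J=0$ in the last two rows, since $c(D_\alpha,\gamma)\ge3$ in the last one.

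In the first three rows, the fibre of $\cT^1_J$ is the space of linear maps from $kq$ to the functions of degree $\delta-\gamma$ on $\mathbb G_m^{\Delta\setminus J}$. So either $\cT^1_J=0$, or
$$
\cT^1_J=\cL_{\tau-\gamma}\quad\text{and}\quad c(D,\gamma)=c(D,\tau)\ \text{ for all }D\in J.
$$
By Lemma~\ref{criterion} and \eqref{bott}, this proves the assertion on uniqueness. It also proves existence, unless we are in the second case and $\gamma=\tau+\beta$ with $\beta\in S$.

In that situation we enlarge $J$. The root $\beta$ is a character of $Q_J$, so it is orthogonal to $S_J$. We claim that $\Delta(\beta)\cap J=\emptyset$. If $\alpha\notin\Sigma$, a common color would give $\Delta(\beta)=J$, that is, $\beta\in S_J$. If $\alpha\in\Sigma$, a common color $D$ would lie in $\bA(\beta)$, whereas $c(D,\beta)=c(D,\gamma-\tau)=0$. This proves the claim.

Since $\langle\gamma,\beta^\vee\rangle=2$, the set $\Delta(\beta)$ contains a positive color $E$. By \eqref{coroot}, any root of $S_{J\cup\{E\}}\setminus S^p$ pairs positively with $\gamma$, and so lies in $\Supp\gamma$. Thus $S_{J\cup\{E\}}$ is $S_J$ or $S_J\cup\{\beta\}$. It follows that $Z_{J\cup\{E\}}=Z_J\times Z''$, where $Z''$ is a line, a plane or the quadric cone in $S^2k^2$. By Lemma~\ref{product}, $\cX_{J\cup\{E\}}$ has a lifting, which we restrict to $\cX_J$.
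\end{proof}

\subsection{Smoothness}
We keep the setting of Section~\ref{local}. Let $\bA^+$ be the set of positive colors in $\bA$.

\begin{proposition}\label{good}
There is a lifting $\cX'_\emptyset$ of $\cX_\emptyset$ with the following properties.

{\rm(a)} For each $D\in\bA^+$, it extends to a lifting of $\cX_D$.

{\rm(b)} If $\gamma$ is a multiple of a simple root $\alpha$, it extends to a lifting of $\cX_{\Delta(\alpha)}$.
\end{proposition}

\begin{proof}
We begin with two observations. First, suppose that $\gamma$ is a multiple of $\alpha\in S$. Then $\alpha$ is orthogonal to $S^p$, so $d_\alpha=1$, and $\alpha$ is the unique critical root. If moreover $\alpha\in\Sigma$, then $\bA^+=\Delta(\alpha)$ by (A1).

Second, let $D\in\bA$ and $E\in\Delta$ be distinct, and suppose that $\{D,E\}$ is not of the form $\Delta(\alpha)$. Then $S_{\{D,E\}}=S_E$, so $Z_{\{D,E\}}$ is the product of a line with $Z_E$.

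\smallbreak
\emph{Case 1: there is a critical root $\alpha\notin\Sigma$ with $d_\alpha\le3$.} The color $E=D_\alpha$ is positive. Lift $\cX_E$ by Lemma~\ref{root}, and let $\cX'_\emptyset$ be the restriction of this lifting. Then (b) holds. To prove (a), let $D\in\bA^+$. By (A1), $\gamma$ is not a positive multiple of an element of $\Sigma\setminus S$, so the lifting of $\cX_E$ is unique. By Lemma~\ref{product}, $\cX_{\{D,E\}}$ has a lifting, and this must extend ours.

\smallbreak
\emph{Case 2: there is no such root, and $|\bA^+|\ge2$.} Fix $E\in\bA^+$. For any other $D\in\bA^+$, the scheme $\cX_{\{D,E\}}$ has a lifting. This follows from Lemma~\ref{root} if $\{D,E\}=\Delta(\alpha)$, since $\alpha$ is then critical by \eqref{coroot}, and from Lemma~\ref{product} otherwise. By Lemma~\ref{single}, all these liftings induce the same lifting of $\cX_E$. Its restriction $\cX'_\emptyset$ satisfies (a), and also (b) by the first observation.

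\smallbreak
\emph{Case 3: there is no such root, and $|\bA^+|\le1$.} Condition (b) is void by the first observation. Put $J=\bA^+$. As $O_J$ is smooth, it suffices to show that $H^2(\cT^0_J)=0$.

If some $\alpha\in S\cap\Sigma$ is critical, then \eqref{coroot} gives $J=\{D\}$ with $c(D,\gamma)\ge2$, so $\cT^0_J=0$. Otherwise every critical root has $d_\alpha\ge4$, and Lemma~\ref{vanishing} of the appendix gives
$$
H^2(Y,\cL_{-\gamma})=H^2(Y,T_Y\otimes\cL_{-\gamma})=0.
$$
For $J=\{D\}$ we conclude by Lemma~\ref{single}. For $J=\emptyset$ we use the tangent sequence of the torsor $O_\emptyset\to Y$, which in degree $-\gamma$ reads
\[
0\to\cL_{-\gamma}^{\oplus\Delta}\to\cT^0_\emptyset\to T_Y\otimes\cL_{-\gamma}\to0.\qedhere
\]
\end{proof}

\begin{proposition}\label{lift}
The family $R$ lifts to a family over $A'$.
\end{proposition}

\begin{proof}
Take $\cX'_\emptyset$ and its extensions $\cX'_J$ from Proposition~\ref{good}. For $\lambda\in\Gamma$ we have exact sequences of $\tG$-modules, compatible with restriction to $O_\emptyset$:
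$$
0\to H^0(O_J,\cO)_{\lambda-\gamma}\xrightarrow{\ \varepsilon\ }\cO(\cX'_J)_\lambda\to\cO(\cX_J)_\lambda\xrightarrow{\ \partial_J\ }H^1(O_J,\cO)_{\lambda-\gamma}.
$$
For $J=\emptyset$ the outer terms are $H^0(Y,\cL_{\lambda-\gamma})$ and $H^1(Y,\cL_{\lambda-\gamma})$.

We claim that $\partial_\emptyset$ vanishes on $V(\lambda)\subset R$. If not, \eqref{bott} gives $\gamma=(\langle\lambda,\alpha^\vee\rangle+1)\alpha$ for some $\alpha\in S$. Then $\langle\lambda-\gamma,\alpha^\vee\rangle<0$, so by \eqref{coroot} the degree $\lambda-\gamma$ does not occur in $p_{J*}\cO$ for $J=\Delta(\alpha)$. By (b), $\partial_\emptyset$ factors on $V(\lambda)$ through $\partial_{\Delta(\alpha)}=0$, a contradiction.

Hence $V(\lambda)$ lifts equivariantly to $\cO(\cX'_\emptyset)_\lambda$. The lift is unique, because $H^0(Y,\cL_{\lambda-\gamma})$ does not contain $V(\lambda)$. For $D\in\bA^+$, the target of $\partial_D$ injects into that of $\partial_\emptyset$. So $V(\lambda)$ also lifts to $\cX'_D$, and by uniqueness the two lifts agree on $\cX'_\emptyset$. We obtain an $A'$-linear map
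$$
\iota:A'\otimes\bigoplus_{\lambda\in\Gamma}V(\lambda)\to\cO(\cX'_\emptyset).
$$
It is injective, since $\cX'_\emptyset$ is flat over $A'$ and $k[X_0]\to\cO(O_\emptyset)$ is injective.

Let us show that its image is a subalgebra. Take $x\in V(\lambda)$ and $y\in V(\mu)$, and choose a homogeneous lift $z$ of $xy\in R$ to the source of $\iota$. Then
$$
\iota(x)\iota(y)-\iota(z)=\varepsilon g,\qquad g\in H^0(Y,\cL_\nu),\quad\nu=\lambda+\mu-\gamma.
$$
Suppose that $g\ne0$. Then $\nu$ is dominant, so $c(D,\nu)\ge0$ for $D\notin\bA$ by \eqref{coroot}. The same inequality is clear for $D\in\bA\setminus\bA^+$. It holds for $D\in\bA^+$ because $g$ is regular on $O_D$. Thus $\nu\in\Gamma$, and $\varepsilon g$ lies in the image of $\iota$.

Finally, take $(x,y,z)=(f_\lambda,f_\mu,f_{\lambda+\mu})$. Then $g$ has weight $\lambda+\mu$, which is not a weight of $H^0(Y,\cL_\nu)$. So $g=0$, and the image of $\iota$ is a family lifting $R$.
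\end{proof}

\begin{theorem}\label{smooth}
The algebra $\mathcal H$ is a polynomial ring on homogeneous generators whose degrees are linearly independent.
\end{theorem}

\begin{proof}
Choose a minimal homogeneous presentation $\mathcal H=k[x_1,\dots,x_N]/I$, so that $I\subset\mathfrak m^2$, where $\mathfrak m=(x_1,\dots,x_N)$. Suppose that $I\ne0$. Pick a homogeneous ideal $I'$ with $\mathfrak mI\subset I'\subset I$ and $\dim I/I'=1$. The degree $\gamma$ of $I/I'$ is a sum of at least two simple roots. For large $n$, the map
$$
A'=k[x]/(I'+\mathfrak m^n)\to A=k[x]/(I+\mathfrak m^n)
$$
has kernel $k\varepsilon\simeq I/I'$. By Proposition~\ref{lift}, the projection $\mathcal H\to A$ lifts to a homomorphism $\mathcal H\to A'$, say $x_i\mapsto x_i+a_i\varepsilon$. Since $\mathfrak m\varepsilon=0$, this substitution does not change the image in $A'$ of an element of $\mathfrak m^2$. So $I$ maps to zero in $A'$, which is absurd.

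Thus $\Hilb(\sS)$ is a $T_\ad$-module. It has finitely many orbits by Theorem~\ref{AB}(iii). A linear relation between its weights would give a non-constant invariant rational function, so there is none.
\end{proof}

\section{Geometrical construction of wonderful varieties}

\subsection{The variety attached to a graded family}
Let $A=k[t_1,\dots,t_n]$, where the $t_i$ have linearly independent degrees $\gamma_i\in\Lambda\cap\mathbb Q\Sigma$. Let $R$ be a graded family over $A$, and put $\cX=\Spec R\subset V\times\mathbb A^n$. Let $\mathring\cX$ be the open set where all components in $V$ are non-zero. The quotient
$$
X(R)=\mathring\cX/\GD
$$
exists and is geometric: it is a closed subscheme of a vector bundle of rank $n$ over $\mathbb P=\prod_D\mathbb P(V(\lambda_D)^*)$.

Put $f=\prod_Df_D$. Let $\cX_f$ and $X(R)_f$ be the open sets where $f\neq0$. Their $G$-translates cover $\mathring\cX$ and $X(R)$, because the $V(\lambda_D)$ are simple and $G$ is irreducible. For $\lambda\in\Lambda$, let $f_\lambda$ be the Laurent monomial of degree $\lambda$ in the $f_D$.

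The stabilizer $P\supset B$ of the line $kf$ corresponds to $S^p$. If $P^u$ is its unipotent radical, then $R^{P^u}=R^U=A[f_D:D\in\Delta]$. The local structure theorem \cite{BLV}, applied to $V(\sum_D\lambda_D)^*$ and pulled back to $\cX$, says that $\cX_f\simeq P^u\times\Spec R[f^{-1}]^{P^u}$ equivariantly. Therefore
\begin{equation}\label{chart}
\cX_f\simeq P^u\times\mathbb A^n\times\GD,\qquad X(R)_f\simeq P^u\times\Spec k[t_1/f_{\gamma_1},\dots,t_n/f_{\gamma_n}].
\end{equation}

Each fibre of $\cX\to\mathbb A^n$ meets $\cX_f$ in a single orbit of $B\times C^\circ$. This orbit is dense in the fibre, since the annihilator of $f$ there is $U$-stable and has no non-zero $U$-invariant. So $\mathring\cX$ is the union of the open $\tG$-orbits of the fibres, as in the introduction.

\begin{proposition}\label{quotient}
Let $A_1\subset A$ be the image of $\mathcal H$.

{\rm(i)} If $A_1$ contains a positive power of each $t_i$, then $X=X(R)$ is wonderful, with $S^p_X=S^p$, $\Sigma_X=\{\gamma_1,\dots,\gamma_n\}$ and $X_B=X_f$.

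{\rm(ii)} If $A_1\subset k[t_j:j\ne i]$ for some $i$, then $X(R)$ is not complete.
\end{proposition}

\begin{proof}
(i) By \eqref{chart}, $X=G\cdot X_f$ is smooth and irreducible, and the $G$-stable divisors $\{t_i=0\}$ are smooth and irreducible with normal crossings. Each stratum defined by these divisors meets $X_f$ in one $B$-orbit, so it is one $G$-orbit. The smallest stratum is $O_\emptyset/\GD=Y$.

To prove completeness, we show that $X\to\mathbb P$ is finite. Since the $\gamma_i$ are linearly independent, each structure constant is a scalar multiple of a monomial in the $t_i$. So for each $i$, some structure constant is a non-zero multiple of a power $t_i^m$ with $m>0$. Each graded piece of $R$ is a multiplicity-free $\tG$-module. Hence $t_i^mV(\nu)\subset V(\lambda)V(\mu)$ for some $\lambda,\mu,\nu\in\Gamma$. It follows that $t_i^mf_\nu$ lies in the subalgebra generated by the $V(\lambda_D)$, and so $(t_i/f_{\gamma_i})^m$ comes from $k[\mathbb P_f]$. As the $t_i/f_{\gamma_i}$ generate $k[X_f]$ over $k[\mathbb P_f]$, the map $X_f\to\mathbb P_f$ is finite. The translates of $\mathbb P_f$ cover $\mathbb P$, so $X\to\mathbb P$ is finite.

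Thus $X$ is wonderful. The divisor of $f$ is $B$-stable and contains no $G$-orbit, and by \eqref{chart} no color meets $X_f$. So $X_B=X_f$. The equation $t_i/f_{\gamma_i}$ has weight $-\gamma_i$, which gives $\Sigma_X$.

(ii) Here $R=R''[t_i]$ for a graded family $R''$ over $k[t_j:j\ne i]$. So $X(R)$ is the total space of a line bundle over $X(R'')$.
\end{proof}

\subsection{The weights of the invariant Hilbert scheme}

\begin{lemma}\label{rankone}
Let $\sigma\in\Sigma$, and let $t$ have degree $\sigma$. There is a graded homomorphism $\mathcal H\to k[t]$ whose image is not $k$.
\end{lemma}

\begin{proof}
By (S), there is a wonderful variety $W$ with $S^p_W=S^p$ and $\Sigma_W=\{\sigma\}$. Its colors are described by Theorem~\ref{invariants}. If $\sigma\in S$, identify the two-element sets $\bA_W$ and $\bA(\sigma)$. Define a homomorphism $\phi:\Lambda\to\mathbb Z\Delta_W$ as follows. The coefficient in $\phi(\lambda)$ of $D\in\bA_W$ is $c(D,\lambda)$. That of a color $D_\beta$ of $W$ is $\langle\lambda,\beta^\vee\rangle$, divided by $2$ if $\sigma=2\beta$.

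By \eqref{coroot}, $\phi$ is well defined, it maps $\Gamma$ into $\mathbb N\Delta_W$, and $V_{\phi(\lambda)}\simeq V(\lambda)$ as $G$-modules for $\lambda\in\Gamma$. Moreover $\phi(\sigma)$ is the class of the closed orbit of $W$. Consider the $\Lambda$-graded algebra
$$
\bigoplus_{\lambda\in\Lambda}H^0\bigl(W,\cO_W(\phi(\lambda))\bigr),
$$
on which $C^\circ\subset\GD$ acts through the grading. It contains the invariant section $t=t_\sigma$ in degree $\sigma$, and $V(\lambda)=V_{\phi(\lambda)}$ in degree $\lambda\in\Gamma$. We take for $f_\lambda$ the canonical section of $\phi(\lambda)$.

We claim that $R=k[t]\otimes\bigoplus_{\lambda\in\Gamma}V(\lambda)$ is a subalgebra. By \eqref{cox}, $V(\lambda)V(\mu)$ lies in a sum of modules $t^mV_{\phi(\nu)}$, where $m\ge0$, $\nu=\lambda+\mu-m\sigma$ and $\phi(\nu)\in\mathbb N\Delta_W$. We must check that $c(D,\nu)\ge0$ for all $D\in\Delta$. This holds for $D\notin\bA$, since $\nu$ is dominant. It holds for $D\in\bA_W$ by the definition of $\phi$. For the remaining $D\in\bA$ it holds because $c(D,\sigma)\le0$ by (A1).

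So $R$ is a graded family over $k[t]$. The $V_{\phi(\lambda_D)}$ have no base point, so the inclusion of $R$ in the above algebra defines a dominant morphism $W\to X(R)$. Hence $X(R)$ is complete, and Proposition~\ref{quotient}(ii) gives the result.
\end{proof}

\begin{theorem}\label{hilb}
We have $\mathcal H=k[x_\sigma:\sigma\in\Sigma]$, a polynomial ring in which $x_\sigma$ has degree $n_\sigma\sigma$ with $n_\sigma\in\{1,2\}$. Thus $\Hilb(\sS)$ is the $T_\ad$-module with weights $-n_\sigma\sigma$. If $\sS$ is spherically closed, every $n_\sigma$ equals $1$.
\end{theorem}

\begin{proof}
By Theorem~\ref{smooth} and \eqref{span}, $\mathcal H$ is a polynomial ring on at most $|\Sigma|$ generators. By Lemma~\ref{rankone}, for each $\sigma\in\Sigma$ one of them has degree $n_\sigma\sigma$ for an integer $n_\sigma\ge1$. These are therefore all the generators.

Restrict the universal family to the $x_\sigma$-axis. Proposition~\ref{quotient}(i) gives a wonderful variety of rank one, which shows that $(S^p,n_\sigma\sigma)$ is compatible. So $n_\sigma\le2$. Suppose that $n_\sigma=2$ and that $\sS$ is spherically closed. Then $\sigma$ is a simple root $\alpha$. By Theorem~\ref{invariants}, the weight of each color of this rank one variety pairs evenly with $\alpha^\vee$. But for $D\in\bA(\alpha)$, the divisor of $f_D$ is a sum of colors, and $\langle\omega_D,\alpha^\vee\rangle=1$. This is a contradiction.
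\end{proof}

\subsection{The wonderful variety attached to a spherical system}
Let $R(\sS)$ be the graded family over $k[t_\sigma:\sigma\in\Sigma]$, with $\deg t_\sigma=\sigma$, defined by $x_\sigma\mapsto t_\sigma^{n_\sigma}$. When $\sS$ is spherically closed, this is the universal family.

\begin{theorem}\label{existence}
The variety $X(\sS)=X(R(\sS))$ is wonderful. Its spherical system is $\sS$, and its total coordinate ring is $R(\sS)$.
\end{theorem}

\begin{proof}
By Proposition~\ref{quotient}(i), $X=X(\sS)$ is wonderful with $S^p_X=S^p$ and $\Sigma_X=\Sigma$. Moreover $\operatorname{div}f=\sum_{E\in\Delta_X}a_EE$ with all $a_E\ge1$. Comparing weights gives
$$
\sum_{D\in\Delta}\omega_D=\sum_{E\in\Delta_X}a_E\,\omega_E.
$$
The sum of the weights of the colors of a spherical system depends only on $S^p$ and $\Sigma$, since its pairing with $\alpha^\vee$ is $e_\alpha|\Delta(\alpha)|$. Hence every $a_E$ equals $1$. So each color $E$ of $X$ occurs in the divisor of exactly one $f_D$, with multiplicity one; write $D=u(E)$.

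We have $\omega_D=\sum_{u(E)=D}\omega_E$. So $u:\Delta_X\to\Delta$ is surjective and maps $\Delta_X(\alpha)$ into $\Delta(\alpha)$. In particular $u^{-1}(\bA)=\bA_X$. Since $t_\sigma/f_\sigma$ is a rational function on $X$, we also have $c_X(E,\sigma)=c(u(E),\sigma)$.

It remains to see that $u$ is injective. Let $u(E)=u(E')=D$, with $E\in\Delta_X(\alpha)$ and $E'\in\Delta_X(\alpha')$. If $D\notin\bA$, then $\alpha=\alpha'$ or $\alpha\sim\alpha'$, so $E=E'$. If $D\in\bA$, then $c_X(E',\alpha)=c(D,\alpha)=1$, so $E'\in\Delta_X(\alpha)$ as well. As $\langle\omega_D,\alpha^\vee\rangle=1$, again $E=E'$. Hence $u$ identifies $\sS_X$ with $\sS$.

The natural homomorphism $R(\sS)\to R(X)$ sends the $t_\sigma$ and $f_D$ to the canonical sections. It is an isomorphism by \eqref{cox}.
\end{proof}

\begin{corollary}[Luna's conjecture]\label{luna}
Every spherical system of $G$ is the system of a wonderful $G$-variety, which is unique up to $G$-isomorphism.
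\end{corollary}

\begin{proof}
Existence is Theorem~\ref{existence}. Let $X$ be any wonderful variety with system $\sS$, and let $C^\circ$ act on $R(X)$ through the grading. By \eqref{cox} and Theorem~\ref{invariants}, $R(X)$ is a graded family over $k[t_\sigma:\sigma\in\Sigma]$. The $V_D$ have no base point, so there is an equivariant morphism $X\to X(R(X))$. The preimage of $X(R(X))_f$ is the affine variety $X_B$, and both have the degree zero part of $R(X)[f^{-1}]$ as coordinate ring. So this morphism is an isomorphism.

Since $\Sigma$ is linearly independent, the family $R(X)$ is given by $x_\sigma\mapsto b_\sigma t_\sigma^{n_\sigma}$ for some scalars $b_\sigma$. None of them is zero, by Proposition~\ref{quotient}(ii). After rescaling the $t_\sigma$ we get $R(X)\simeq R(\sS)$, and hence $X\simeq X(\sS)$.
\end{proof}

\begin{remark}\label{variants}
(i) The radical of a connected reductive group acts trivially on its wonderful varieties. By \eqref{chart}, a central subgroup of $G$ acts trivially on $X(\sS)$ exactly when all spherical roots are trivial on it. So Corollary~\ref{luna} holds for every connected reductive group, and in particular for adjoint groups. For adjoint groups, and for spherically closed systems, the set $2\Sigma$ may be omitted from the definition of $\sim$, as it is in \cite{C2}.

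(ii) One sometimes requires only that no two elements of $\Sigma$ be proportional. This defines the same systems. Indeed, two distinct elements $\sigma,\sigma'$, together with $S^p$ and the relevant sets $\bA(\alpha)$, then form a spherical system in our sense. By Theorem~\ref{existence} they are the spherical roots of a wonderful variety. They therefore form a basis of a root system \cite{Br1}, so $(\sigma,\sigma')\le0$. Vectors which lie in an open half-space and have pairwise non-positive scalar products are linearly independent.
\end{remark}

\appendix
\section{A vanishing lemma on flag varieties}

We use the notation $Y$, $F_\alpha$, $d_\alpha$, $m_\alpha$ of Section~\ref{open}. Let $\gamma\in\Lambda$, and recall that $\alpha\in S\setminus S^p$ is critical if $\langle\gamma,\alpha^\vee\rangle\ge m_\alpha$.

\begin{lemma}\label{vanishing}
If $d_\alpha\ge4$ for every critical root $\alpha$, then
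$$
H^2(Y,\cL_{-\gamma})=H^2(Y,T_Y\otimes\cL_{-\gamma})=0.
$$
\end{lemma}

\begin{proof}
Suppose first that there is no critical root. Since $K_Y$ restricts to $K_{F_\alpha}$ on each $F_\alpha$, the line bundle $N=K_Y^{-1}\otimes\cL_{-\gamma}$ is ample. With $n=\dim Y$, our two bundles are $\Omega^n_Y\otimes N$ and $\Omega_Y^{n-1}\otimes N$. The Kodaira--Akizuki--Nakano theorem \cite{AN} states that $H^q(Y,\Omega^p_Y\otimes N)=0$ for $p+q>n$, which gives the result.

Now let $\alpha$ be critical, and put $F=F_\alpha$ and $d=d_\alpha\ge4$. By the Leray spectral sequence, it suffices to show that both bundles have no cohomology on $F$ in degrees $\le2$. The bundle $T_Y|_F$ is an extension of a trivial bundle by $T_F$. Moreover $\cL_{-\gamma}|_F=K_F\otimes\cL_{-\lambda}$, where $\lambda$ is a dominant weight of the simple group acting on $F$. Since $d-2\ge2$, Serre duality reduces us to showing that
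$$
H^j(F,\cL_\lambda)=H^j(F,\Omega^1_F\otimes\cL_\lambda)=0\qquad(j\ge2).
$$
The first group vanishes because $\lambda$ is dominant.

For the second, pull back to the full flag variety. There $\Omega^1_F\otimes\cL_\lambda$ is filtered by line bundles $\cL_{\lambda-\eta}$, where $\eta$ is a positive root. Let $\rho$ be half the sum of the positive roots. By Bott's theorem, it suffices to show that $\langle\lambda+\rho-\eta,\beta^\vee\rangle<0$ for at most one positive root $\beta$.

For such a root, the height of $\beta^\vee$ is less than $\langle\eta,\beta^\vee\rangle\le3$. The value $3$ occurs only when $\beta$ is a short root in type $\mathsf G_2$, and then $\beta^\vee$ has height $1$, $4$ or $5$. So $\beta$ is simple and $\langle\eta,\beta^\vee\rangle\ge2$. In particular, the angle between $\beta$ and $\eta$ is at most $\pi/4$. Distinct simple roots form an angle of at least $\pi/2$. If two of them had this property, they would be orthogonal and $\eta$ would be a positive combination of them. This is impossible, since the support of a root is connected.
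\end{proof}

\end{document}
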